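# Straightening maps at the boundary of hyperbolic components: discontinuity and rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Bers slice of degree $d$ consists of the matings of a fixed Blaschke product with a varying one. Any two slices are canonically isomorphic. We prove that for $d\ge 3$ the isomorphism between two distinct slices never extends continuously to the boundary, although it induces a homeomorphism of the boundaries modulo quasiconformal conjugacy. This is the analogue, asked for by McMullen, of a theorem of Kerckhoff and Thurston. We also show that a canonical isomorphism between primitive hyperbolic components of polynomials extends continuously only when the components are of disjoint type or differ by a rotation.

## Introduction

All hyperbolic components of the Mandelbrot set look alike. The multiplier identifies each of them with the unit disk, and the identification extends to a homeomorphism of the closures. In higher degree the first half of this picture survives. Milnor [Mi] proved that bounded hyperbolic components with the same mapping schema are canonically biholomorphic, up to finitely many choices. Similarly, the matings of a fixed Blaschke product $A$ with all others of the same degree form a *Bers slice* $\mathcal S(A)$, and any two slices are canonically isomorphic. This paper concerns the second half of the picture: do these isomorphisms extend to the boundary?

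For quasi-Fuchsian groups, Kerckhoff and Thurston [KT] found Bers slices between which there is no continuous extension. Ohshika [Oh] showed that the boundaries nevertheless agree modulo quasiconformal conjugacy. McMullen's list of analogies with Teichmüller theory [Mc] raises the corresponding problem for rational maps. We phrase it as follows.

**Problem.** *Show that for $d\ge3$ the isomorphism between distinct Bers slices does not extend continuously to the boundary, but identifies the boundaries modulo quasiconformal conjugacy.*

Our first goal is to solve this problem, for every pair of slices and in every degree (Theorems A and B). Our second goal is to treat Milnor's isomorphisms between primitive hyperbolic components (Theorem C). We do not treat non-primitive components, and we do not decide whether the closures are homeomorphic by some non-dynamical map.

The approach is that of Inou and Kiwi [IK]. We regard a hyperbolic component as part of a compact family of polynomial-like maps over a schema, and we compare two families by straightening. The canonical isomorphisms are then restrictions of straightening maps, realized by uniformly quasiconformal conjugacies. We approach one parabolic boundary point along many horocycles. The relative position of two critical orbits in the attracting basin is preserved by straightening. In the limit, this single invariant determines every Taylor coefficient of the horn map. Continuity therefore forces two horn maps to coincide, and this yields a conformal conjugacy across the Julia set.

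Douady and Hubbard [DH] were the first to use parabolic implosion to show that straightening can be discontinuous in degree three. Inou [I1] proved that the straightening maps of [IK] are discontinuous outside disjoint type. The plan of deducing an analytic conjugacy from continuity, and then a global relation, is his; see also [I2] and [IM]. Those results concern a whole renormalization locus, and they leave open whether the restriction to one hyperbolic component extends continuously. Such an extension can exist. Cao, Wang and Yin [CWY] obtained one for capture components in subfamilies where the attracting cycles are kept superattracting. What is new here is the recovery of the horn map from perturbations that stay inside the component. The proof of Theorem B is short, and rests on a compactness argument from [DH].

## 1. Outline of results

Paragraphs 1.1 and 1.2 fix terminology. The theorems are stated in 1.3 and 1.4.

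### 1.1. Polynomial-like maps over schemata

We follow [IK]. A *schema* $T$ is a finite set of vertices, a self-map $\sigma$ of this set, and a degree function $\delta\ge2$. A *polynomial-like map over $T$* is a collection of proper holomorphic maps $f_v:V'_v\to V_{\sigma(v)}$ of degree $\delta(v)$ between disks $V'_v\Subset V_v$. Its filled Julia set is denoted by $K(f)$. A *hybrid conjugacy* is a fiber-preserving quasiconformal conjugacy between neighborhoods of filled Julia sets, whose $\bar\partial$-derivative vanishes almost everywhere on $K(f)$.

Let $\operatorname{Poly}(T)$ be the space of monic centered polynomial maps over $T$. Let $\mathcal C(T)$ be the subset on which every fiber of the filled Julia set is connected. A polynomial-like map with connected fibers is hybrid conjugate to an element of $\mathcal C(T)$, which is unique once an external marking is chosen [IK, Theorem A]. If $T$ has a single vertex, of degree $d$, we write $\operatorname{Poly}(d)$ and $\mathcal C(d)$.

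### 1.2. Principal maps and cusps

Choose a *base vertex* in each cycle of $\sigma$. The first return map to the fiber over a base vertex $v$ is a polynomial-like map $F_v$. The *marked value* of a critical point is its first iterate, at a positive time, that lies over a base vertex. Every critical value of $F_v$ is a marked value.

We call $f$ *principal* if each $F_v$ has an attracting fixed point whose immediate basin contains all marked values over $v$. We call $f$ a *cusp* if the same holds, except that at exactly one base vertex $v_0$ the fixed point is *simple parabolic*, that is, of multiplicity two. Both notions are invariant under quasiconformal conjugacy.

For a cusp, write $F=F_{v_0}$. Let $U$ be the immediate parabolic basin and $\Phi:U\to\mathbb C$ an attracting Fatou coordinate. Since $U$ contains the critical values of $F$, it is completely invariant. The straightening of $F$ is geometrically finite, so $K(F)=\overline U$ is a closed Jordan disk. There is no critical point on $\partial U$.

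The *height* of $z\in U$ is $\operatorname{Im}\Phi(z)$. The cusp is *non-resonant* if two marked values $a_1,a_2\in U$ satisfy $\Phi(a_1)-\Phi(a_2)\notin\mathbb Q$.

### 1.3. Bers slices

Let $\mathcal B_d$ be the set of Blaschke products of degree $d$ that fix $0$ and $1$. The fixed point $1$ serves as an external marking. Put $\mathbb E=\widehat{\mathbb C}\setminus\overline{\mathbb D}$.

For $A\in\mathcal B_d$, let $\mathcal C(A)$ be the set of rational maps $f$ of degree $d$ for which there is a univalent map $\psi_f:\mathbb E\to\widehat{\mathbb C}$ satisfying
$$\psi_f(z)=z+O(1/z),\qquad f\circ\psi_f=\psi_f\circ A .$$
The image of $\psi_f$ is the basin of $\infty$. Near its complement $K(f)$, the map $f$ is polynomial-like of degree $d$. Normalized univalent maps form a compact family, so $\mathcal C(A)$ is compact and $\psi_f$ depends continuously on $f$. Note that $\mathcal C(z^d)=\mathcal C(d)$.

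The *Bers slice* $\mathcal S(A)$ is the open subset of $\mathcal C(A)$ formed by the principal maps. These are the matings of $A$ with other Blaschke products. We put $\partial\mathcal S(A)=\overline{\mathcal S(A)}\setminus\mathcal S(A)$.

Given $A,A'\in\mathcal B_d$, fix a quasiconformal homeomorphism $\theta$ of $\overline{\mathbb E}$ that fixes $1$ and $\infty$ and conjugates $A$ to $A'$ near the unit circle. For $f\in\mathcal C(A)$, transport the Beltrami form of $\theta$ by $\psi_f$, extend it by zero on $K(f)$, and integrate. After an affine normalization we obtain a quasiconformal map $h$ of the sphere and a map $g\in\mathcal C(A')$ with
$$h\circ\psi_f=\psi_g\circ\theta,\qquad h\circ f=g\circ h\ \text{ near }K(f). \tag{1.1}$$
Here $h$ is a hybrid conjugacy, with the same maximal dilatation as $\theta$. The *straightening map* $\chi:f\mapsto g$ is a bijection $\mathcal C(A)\to\mathcal C(A')$, independent of $\theta$ [DH]. Its restriction $\mathcal S(A)\to\mathcal S(A')$ is the canonical isomorphism of slices.

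**Theorem A (Discontinuity).** *Let $d\ge3$, and let $A\ne A'$ belong to $\mathcal B_d$. Then $\mathcal C(A)$ contains non-resonant cusps. They all lie on $\partial\mathcal S(A)$, and $\chi:\mathcal S(A)\to\mathcal S(A')$ has a limit at none of them. In particular, this map has no continuous extension to $\overline{\mathcal S(A)}$.*

The restriction on $d$ is necessary, since straightening is continuous in degree two [DH].

For $f,f'\in\mathcal C(A)$, write $f\sim f'$ if $\psi_{f'}\circ\psi_f^{-1}$ extends to a quasiconformal conjugacy of the sphere. The *reduced boundary* is $\partial\mathcal S(A)/\!\sim$, with the quotient topology.

**Theorem B.** *For all $A,A'\in\mathcal B_d$, the cluster values of $\chi:\mathcal S(A)\to\mathcal S(A')$ define a homeomorphism between the reduced boundaries.*

### 1.4. Primitive components

A bounded hyperbolic component $\mathcal H\subset\operatorname{Poly}(d)$ is *primitive* if the bounded Fatou components of its center have disjoint closures. It is of *disjoint type* if its maps have $d-1$ attracting cycles.

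Let $\mathcal H$ be primitive, with schema $T$. Let $\mathcal R(\mathcal H)$ be the set of polynomials that are renormalizable with respect to the rational lamination of the center. The renormalization of $f\in\mathcal R(\mathcal H)$ is a polynomial-like map over $T$, built from iterates of $f$, whose filled Julia set contains every critical point of $f$. We call $f$ principal, or a cusp, if its renormalization is one. An internal angle system determines a straightening map $\chi_{\mathcal H}:\mathcal R(\mathcal H)\to\mathcal C(T)$. We use two facts.

* **(R1)** The set $\mathcal R(\mathcal H)$ is compact. The map $\chi_{\mathcal H}$ is injective, and biholomorphic over the hyperbolic maps [IK, Theorems B, C, D]. It is surjective [SW].
* **(R2)** Near each point of $\mathcal R(\mathcal H)$, the renormalizations extend to an analytic family of polynomial-like maps, parametrized by an open subset of $\operatorname{Poly}(d)$. A member of this family has connected fibers exactly when its parameter lies in $\mathcal R(\mathcal H)$ [IK, Lemmas 5.13 and 5.15, and the proof of Theorem 8.1].

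The principal maps in $\mathcal C(T)$ form a union of hyperbolic components. Each component has a postcritically finite center [Mi], and the only such principal map is $(z^{\delta(v)})_v$. So they form a single component, and $\mathcal H$ is the set of principal maps in $\mathcal R(\mathcal H)$.

If $\mathcal H'$ is a second primitive component with schema $T$, we call $\chi_{\mathcal H'}^{-1}\circ\chi_{\mathcal H}:\mathcal H\to\mathcal H'$ a *straightening isomorphism*.

**Theorem C.** *Let $\chi:\mathcal H\to\mathcal H'$ be a straightening isomorphism between primitive components of $\operatorname{Poly}(d)$.*

1. *If $\mathcal H$ is of disjoint type, then $\chi$ extends to a homeomorphism of the closures.*
2. *If $\mathcal H$ is not of disjoint type and $\chi$ extends continuously to $\overline{\mathcal H}$, then $\mathcal H'=\ell\,\mathcal H\,\ell^{-1}$ for a rotation $\ell(z)=\zeta z$ with $\zeta^{d-1}=1$.*

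Part 1 follows at once from [IK, Theorem E], which states that both straightening maps are homeomorphisms in this case. The exception in part 2 is necessary, since conjugation by $\ell$ is itself a straightening isomorphism.

## 2. Parabolic implosion

This section recalls the perturbation theory that we need, and derives a criterion for a perturbed cusp to be principal.

### 2.1. Horn maps

Let $F$ be a rational map with a simple parabolic fixed point $p$ and immediate basin $U$. The coordinate $\Phi$ satisfies $\Phi\circ F=\Phi+1$. It is injective on an attracting petal that absorbs every orbit in $U$. Put
$$W=\exp(2\pi i\Phi):U\to\mathbb C^* .$$
This map is onto, and $W(z)=W(z')$ exactly when the orbits of $z$ and $z'$ meet.

The repelling Fatou parametrization $\Psi:\mathbb C\to\widehat{\mathbb C}$ satisfies $\Psi(\zeta+1)=F(\Psi(\zeta))$. It is univalent on a left half-plane, and it sends an upper half-plane into $U$. Given $\Phi$, we normalize $\Psi$ so that
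$$\Phi(\Psi(\zeta))=\zeta+o(1)\qquad\text{as }\operatorname{Im}\zeta\to+\infty .$$
The *horn map* $E(w)=w+O(w^2)$ is defined on a disk $|w|\le c$ by $E(e^{2\pi i\zeta})=W(\Psi(\zeta))$.

For $s\in\mathbb C$, put $\rho=e^{2\pi is}$ and $L_s=\Psi\circ(\Phi+s)$. Then
$$L_s(z)\in U\quad\text{and}\quad W(L_s(z))=E(\rho W(z))\qquad\text{whenever }|\rho W(z)|<c. \tag{2.1}$$

### 2.2. Perturbations

Let $F_n\to F$ be rational maps of the same degree, where $n$ runs through an infinite set of positive integers. We say that the sequence *has phase $s$* if $F_n$ has a fixed point $p_n\to p$ with multiplier
$$\mu_n(s)=\exp\frac{2\pi i}{n-s}.$$
This fixed point is attracting when $\operatorname{Im}s>0$.

**Theorem 2.1** (Douady, Lavaurs, Shishikura; see [La] and [Sh]). *Given a neighborhood $N$ of $p$, there are $c>0$ and a fundamental crescent $S\subset N$ in the attracting petal such that the following hold for every $s$ and every sequence of phase $s$.*

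1. *$F_n^n\to L_s$ locally uniformly on $U$.*
2. *For large $n$ there are fundamental crescents $S_n\to S$ and isomorphisms $W_n:S_n/F_n\to\mathbb C^*$. The maps $W_n$ converge to $W$, and the end $W_n=0$ corresponds to $p_n$.*
3. *A point of $S_n$ with coordinate $w$, where $|\rho w|<c$, returns to $S_n$ without leaving $N$. The return has coordinate $E_n(\rho w)$, where $E_n(0)=0$ and $E_n\to E$ uniformly on $|w|\le c$.*

**Lemma 2.2.** *Let $f$ be a cusp whose return map $F$ is the restriction of a rational map. For every $R>0$ there is $Y>0$ with the following property. Let $f_n\to f$ be polynomial-like maps over $T$ whose return maps at $v_0$ are restrictions of a sequence of phase $s$, with $\operatorname{Im}s>Y$. Then each compact subset of $\{z\in U:|W(z)|<R\}$ lies, for large $n$, in the basin of $p_n$ inside $K(F_n)$.*

*Moreover, if $\operatorname{Im}s$ is large enough, then $f_n$ is principal for large $n$.*

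*Proof.* Choose $N$ compactly contained in the domain of the polynomial-like map $F$. Decrease $c$ so that $|E(w)|\le2|w|$ for $|w|\le c$. Then $|E_n(w)|\le3|w|$ on this disk for large $n$.

Choose $Y$ so that $|\rho|<1/6$ and $|\rho|R<c$. The return map of Theorem 2.1 then at least halves $|w|$ on the disk $|w|<R$. Hence every point of $S_n$ with $|W_n|<R$ stays in $N$ and converges to $p_n$.

Let $X$ be a compact subset of $\{|W|<R\}$. After a bounded number of steps, the $F$-orbit of each $z\in X$ merges with the orbit of a point of $S$ with coordinate $W(z)$. By continuity, the $F_n$-orbit of $z$ merges with the orbit of a point of $S_n$ with a nearby coordinate. This proves the first assertion.

For the second, take a compact connected set $X\subset U$ whose interior contains the marked values over $v_0$, as well as some point and its image. Take $R>\max_X|W|$. For large $n$, the set $X$ lies in one component of the basin of $p_n$. This component meets its image, so it is the immediate basin, and it contains the marked values of $f_n$ over $v_0$. The conditions at the other base vertices are open. ∎

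## 3. Cusps

We first construct cusps in general position. Then we show that a cusp can be approached from within the hyperbolic component with any phase of large imaginary part.

### 3.1. Cusps in general position

**Lemma 3.1.** *Suppose that at least two critical points over $T$, counted with multiplicity, have their marked values over the base vertex $v_0$. Then $\mathcal C(T)$ contains a cusp, parabolic at $v_0$, such that:*

1. *its critical points are simple, and their orbits are infinite and pairwise disjoint;*
2. *its marked values over $v_0$ have pairwise distinct heights.*

*In particular, this cusp is non-resonant.*

*Proof.* Define $P^0$ by $P^0_u(z)=z^{\delta(u)}+c_v$ if $\sigma(u)$ is a base vertex $v$, and by $P^0_u(z)=z^{\delta(u)}$ otherwise. The return map at $v$ has the form $z^D+c_v$, and all marked values over $v$ equal $c_v$. Choose $c_{v_0}>0$ so that the return map has a parabolic fixed point. Choose the other $c_v>0$ small. Then $P^0$ is a cusp.

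The orbit of $c_v$ is positive and increasing, so it never meets the critical point. Thus the Fatou or Koenigs coordinate is injective near $c_v$, and the Koenigs coordinate is nonzero there. It follows that, for cusps near $P^0$, distinct points near $c_v$ have infinite and disjoint orbits.

Parametrize $\operatorname{Poly}(T)$ by labeled critical points and constant terms. We claim that no two marked values over the same base vertex agree identically.

* Suppose the critical points lie in the same fiber $u$. Generically their images $x,x'$ under $P_u$ are distinct. The marked values are $\Pi(x)$ and $\Pi(x')$, where $\Pi$ is a nonconstant polynomial that does not involve $P_u$. Changing the constant term of $P_u$ gives $\Pi(x+t)$ and $\Pi(x'+t)$, which differ for most $t$.
* Suppose they lie in different fibers. The map on one of these two fibers is not used in computing the other marked value. Changing its constant term moves only one of the two values.

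Now add the same constant $t$ to every $P_u$ with $\sigma(u)=v_0$. This adds $t$ to the return map and to all marked values over $v_0$, so their differences do not change. By the implicit function theorem, for $P$ near $P^0$ there is a holomorphic choice $t=t(P)$, with $t(P^0)=0$, for which the shifted map is a cusp.

For generic $P$ this cusp has distinct marked values, which gives part 1. Each difference $\Phi(a)-\Phi(a')$ of marked values over $v_0$ is holomorphic in $P$. It vanishes at $P^0$, but not identically. Its imaginary part is therefore nonzero on an open dense set, which gives part 2. ∎

### 3.2. Approaching a cusp

**Proposition 3.2.** *Let $f$ be a cusp, and let $\operatorname{Im}s$ be sufficiently large.*

1. *If $f\in\mathcal C(A)$, there is a sequence $f_n\to f$ in $\mathcal S(A)$ of phase $s$.*
2. *If $f\in\mathcal R(\mathcal H)$, there is a sequence $f_n\to f$ in $\operatorname{Poly}(d)$ whose return maps at $v_0$ have phase $s$. Every such sequence eventually lies in $\mathcal H$.*

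*Proof.* (1) Put $V=\mathbb C\setminus\psi_f(\{|z|\ge r\})$ and $V'=f^{-1}(V)\Subset V$. We take $r>1$ so close to $1$ that $\overline V\setminus K(f)$ contains no critical point or pole of $f$. Let $\beta$ be a smooth function with compact support in $V$, equal to $1$ near $\overline{V'}$. Define
$$\tilde f_n=f+(\mu_n(s)-1)\,\beta\cdot(f-p).$$

Near $\overline{V'}$ this is the rational map $p+\mu_n(s)(f-p)$. By Lemma 2.2, its polynomial-like restriction is principal for large $n$.

The map $\tilde f_n$ is holomorphic off the support $Z$ of $d\beta$. On $Z$ it is quasiregular, with dilatation tending to $1$. For large $n$ it sends $Z$ into $\widehat{\mathbb C}\setminus\overline V$, which is forward invariant and on which $\tilde f_n=f$. So every orbit meets $Z$ at most once.

Pulling back the standard structure on $\widehat{\mathbb C}\setminus\overline V$ gives an invariant Beltrami form. It vanishes outside $V$ and on the filled Julia set, and its norm tends to $0$. Integrate it by a map $\xi_n$ with $\xi_n\circ\psi_f(z)=z+O(1/z)$. Then $\xi_n\to\mathrm{id}$, and the rational maps $f_n=\xi_n\circ\tilde f_n\circ\xi_n^{-1}$ converge to $f$. They have phase $s$, since $\xi_n$ is conformal near $p$.

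The map $\xi_n\circ\psi_f$ conjugates $A$ to $f_n$ on $|z|>r$. The rest of the basin of $\infty$ contains no critical point, so successive lifts extend this conjugacy univalently to $\mathbb E$. Hence $f_n\in\mathcal S(A)$.

(2) The return map is a restriction of an iterate $f^m$. Consider the hypersurface $\{(g,z):g^m(z)=z\}$. Each of its irreducible components projects onto $\operatorname{Poly}(d)$, so it contains a point with $g=z^d$, where the multiplier is not $1$. The multiplier is therefore nonconstant on some analytic disk through $(f,p)$. It takes the values $\mu_n(s)$ at points converging to $(f,p)$.

For any sequence of phase $s$, (R2) and Lemma 2.2 show that $f_n$ is eventually a principal map in $\mathcal R(\mathcal H)$. That is, $f_n\in\mathcal H$. ∎

## 4. Discontinuity of straightening maps

Theorems A and C both rest on the next statement.

**Key Lemma 4.1.** *Let $f$ and $g$ be polynomial-like maps over $T$, whose return maps $F$ and $G$ at $v_0$ are restrictions of rational maps. Suppose that $f$ is a non-resonant cusp. Suppose that for every $s$ with large imaginary part there are principal maps $f_n\to f$ and $g_n\to g$ such that:*

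1. *their return maps are restrictions of rational maps $F_n\to F$ and $G_n\to G$, of the same degrees as $F$ and $G$, and $(F_n)$ has phase $s$;*
2. *there are hybrid conjugacies $h_n$ from $f_n$ to $g_n$ that lie in a compact family, independent of $s$, of uniformly quasiconformal embeddings of a fixed neighborhood of $K(f)$.*

*Then some limit $h$ of these conjugacies is a quasiconformal conjugacy from $f$ to $g$ with the following property. The restriction $h|_{K(F)}$ extends to a conformal conjugacy from $F$ to $G$ between neighborhoods of $K(F)$ and $K(G)$.*

We deduce Theorem A in 4.1, and prove the Key Lemma in 4.2.

### 4.1. Proof of Theorem A

Since $d\ge3$, Lemma 3.1 gives a non-resonant cusp in $\mathcal C(d)$. Straightening carries it to a non-resonant cusp in $\mathcal C(A)$. By Proposition 3.2, every cusp of $\mathcal C(A)$ lies on $\partial\mathcal S(A)$.

Suppose that $\chi|_{\mathcal S(A)}$ has a limit $g$ at a non-resonant cusp $f$. For each $s$, take $f_n$ from Proposition 3.2 and put $g_n=\chi(f_n)$. Then $g_n\to g$. The conjugacies (1.1) form a compact family, so the Key Lemma applies.

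We obtain a map $h$ that still satisfies $h\circ\psi_f=\psi_g\circ\theta$. We also obtain a conformal conjugacy $\eta$ near $K(f)$ that agrees with $h$ on $K(f)$.

The map $\psi_g^{-1}\circ\eta\circ\psi_f$ conjugates $A$ to $A'$ conformally on a one-sided neighborhood of the unit circle. By Schwarz reflection it extends to an analytic diffeomorphism of the circle. The Julia sets are Jordan curves, so $\psi_f$ and $\psi_g$ extend homeomorphically to the circle. Since $\eta=h$ on $K(f)$, the diffeomorphism is $\theta$.

We finish as in [SS]. Lebesgue measure is invariant and ergodic for both $A$ and $A'$, because they fix $0$. Its image under $\theta$ is absolutely continuous and $A'$-invariant, so it is Lebesgue measure. Thus $\theta$ is a rotation of the circle. As $\theta(1)=1$, it is the identity. Hence $A=A'$, a contradiction. ∎

### 4.2. Proof of the key lemma

Let $E(w)=w\,e(w)$ be a germ with $e(0)=1$, and put $E_\rho(w)=E(\rho w)$. On any fixed disk, for small $\rho\neq0$, the Koenigs coordinate of $E_\rho$ is
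$$\kappa^E_\rho(w)=\lim_{k\to\infty}\rho^{-k}E_\rho^k(w)=w\prod_{k\ge0}e\big(\rho E^k_\rho(w)\big).$$

**Lemma 4.2.** *Let $E$ and $\tilde E$ be germs tangent to the identity. Let $w_1,w_2\in\mathbb C^*$ be such that $w_1/w_2$ is not a root of unity. Suppose that*
$$\frac{\kappa^E_\rho(w_1)}{\kappa^E_\rho(w_2)}=\frac{\kappa^{\tilde E}_\rho(w_1)}{\kappa^{\tilde E}_\rho(w_2)}$$
*along a sequence $\rho\to0$. Then $E=\tilde E$.*

*Proof.* Otherwise $e(w)-\tilde e(w)=bw^l+O(w^{l+1})$, with $b\ne0$ and $l\ge1$. Work on a fixed disk containing $w_1$ and $w_2$. For small $\rho$, both $E_\rho$ and $\tilde E_\rho$ are $2|\rho|$-Lipschitz on this disk, and they differ by $O(|\rho|^{l+1})$. Hence, for $k\ge1$,
$$E_\rho^k(w)=O\big((2|\rho|)^k\big),\qquad E^k_\rho(w)-\tilde E^k_\rho(w)=O\big(k(2|\rho|)^{k-1}|\rho|^{l+1}\big).$$

Compare the two infinite products factor by factor. The factors with $k=0$ have ratio $1+b\rho^lw^l+O(|\rho|^{l+1})$. The logarithms of the remaining ratios add up to $O(|\rho|^{l+1})$. Therefore
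$$\kappa^E_\rho(w)/\kappa^{\tilde E}_\rho(w)=1+b\rho^lw^l+O(|\rho|^{l+1}).$$
By hypothesis, the left side takes equal values at $w_1$ and $w_2$. So $w_1^l=w_2^l$, a contradiction. ∎

*Proof of Key Lemma 4.1.* Subscripts $F$ and $G$ distinguish the objects of Section 2 for the two maps. Fix marked values $a_1,a_2$ such that the points $w_i=W_F(a_i)$ have a ratio that is not a root of unity.

**Step 1. Limit conjugacies.** Choose $R_j\to\infty$ and phases $s_j$ such that Lemma 2.2 applies to $R_j$ and $s_j$. Put $\rho_j=e^{2\pi is_j}$; we may assume $R_j\rho_j\to0$.

For each $j$, let $h^{(j)}$ be a subsequential limit of the conjugacies $h_n$ belonging to $s_j$. It is a quasiconformal conjugacy from $f$ to $g$. In particular $g$ is a cusp, and $h^{(j)}(U_F)=U_G$. Since $h_n$ is conformal near $p_n$, the subsequence $(G_n)$ also has phase $s_j$.

By Lemma 2.2, every compact subset of
$$\Omega_j=\{z\in U_F:|W_F(z)|<R_j\}$$
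eventually lies in the interior of $K(F_n)$. There $h_n$ is conformal and satisfies $h_n\circ F_n^n=G_n^n\circ h_n$. Passing to the limit with Theorem 2.1, we find that
$$h^{(j)}\text{ is conformal on }\Omega_j,\qquad h^{(j)}\circ L^F_{s_j}=L^G_{s_j}\circ h^{(j)}\ \text{ on }\Omega_j. \tag{4.1}$$

Each $h^{(j)}(a_i)$ is a marked value of $g$. After passing to a subsequence, these points do not depend on $j$, and $h^{(j)}$ converges to a quasiconformal conjugacy $h$. The sets $\Omega_j$ exhaust $U_F$, so $h$ is conformal on $U_F$. Thus $\Phi_G\circ h$ is an attracting Fatou coordinate for $F$. We normalize $\Phi_G$ so that
$$\Phi_G\circ h=\Phi_F. \tag{4.2}$$

**Step 2. The horn maps agree.** The conjugacy $h^{(j)}$ respects grand orbits. So it induces a homeomorphism $\hat h_j$ of $\mathbb C^*$ with $\hat h_j\circ W_F=W_G\circ h^{(j)}$. This homeomorphism preserves the orientation and the generator of $\pi_1(\mathbb C^*)$, so it preserves each end.

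By (4.1), $\hat h_j$ extends to a univalent map on $|w|<R_j$ that fixes $0$. By (4.2), $\hat h_j(w_i)=w_i$. By (2.1) and (4.1),
$$\hat h_j\big(E_F(\rho_jw)\big)=E_G\big(\rho_j\hat h_j(w)\big)$$
whenever $|w|<R_j$ and $\rho_j\hat h_j(w)$ is small.

For large $j$ we can iterate this identity, starting at $w_i$, because both orbits contract towards $0$. Dividing the $k$-th iterates by $\rho_j^k$ and letting $k\to\infty$ gives
$$\kappa^{E_G}_{\rho_j}(w_i)=\hat h_j'(0)\,\kappa^{E_F}_{\rho_j}(w_i),\qquad i=1,2 .$$
Lemma 4.2 now shows that $E_F=E_G$.

**Step 3. Extension across one boundary point.** The maps $\Phi_F\circ\Psi_F$ and $\Phi_G\circ\Psi_G$ lift the same horn map, and both are $\zeta+o(1)$. So they agree on an upper half-plane. Let $D$ be the component of $\Psi_F^{-1}(U_F)$ that contains this half-plane.

Take $\zeta$ in a small disk in the half-plane, and take $k$ large. The points $h(\Psi_F(\zeta+k))$ and $\Psi_G(\zeta+k)$ both lie in the attracting petal of $G$. By (4.2) they have the same image under $\Phi_G$, so they coincide. By the identity theorem,
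$$h\circ\Psi_F=\Psi_G\quad\text{on }D .$$

The domain $D$ is invariant under integer translations. It is not all of $\mathbb C$, because $U_F$ is bounded. Hence there is a point $\zeta_0\in\partial D$ in a left half-plane where both $\Psi_F$ and $\Psi_G$ are univalent. Put $x=\Psi_F(\zeta_0)\in\partial U_F$.

Since $U_F$ is a Jordan domain, $x$ has a small neighborhood $N$ for which $N\cap U_F$ is connected. The local branch of $\Psi_F^{-1}$ therefore maps $N\cap U_F$ into $D$. Consequently $\eta=\Psi_G\circ\Psi_F^{-1}$ is univalent on $N$ and agrees with $h$ on $N\cap\overline{U_F}$.

**Step 4. Extension across the whole boundary.** Every $y\in\partial U_F$ equals $F^k(x')$ for some $k$ and some $x'\in N\cap\partial U_F$. There are no critical points on $\partial U_F$ or $\partial U_G$. So $G^k\circ\eta\circ F^{-k}$, with the branch sending $y$ to $x'$, is a univalent extension of $h|_{\overline{U_F}}$ near $y$.

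These local extensions agree on $U_F$, so they glue on a neighborhood of $\overline{U_F}$. The resulting map is locally injective, and injective on $\overline{U_F}$. It is therefore univalent on a smaller neighborhood. By the identity theorem it conjugates $F$ to $G$. ∎

## 5. Reduced boundaries

Here we show that the discontinuity occurs only within quasiconformal conjugacy classes.

*Proof of Theorem B.* Let $\Gamma$ be the closure of the graph of $\chi|_{\mathcal S(A)}$ in $\mathcal C(A)\times\mathcal C(A')$. The maps $h$ in (1.1) form a compact family. So every $(f,g)\in\Gamma$ satisfies (1.1) for some quasiconformal $h$, which need not be hybrid.

In particular, $f$ is principal exactly when $g$ is. The non-principal pairs form a compact set $\Gamma_0$, which projects onto both $\partial\mathcal S(A)$ and $\partial\mathcal S(A')$.

Let $(f,g)$ and $(f',g')$ lie in $\Gamma_0$, with maps $h$ and $h'$. Suppose that a conjugacy $k$ realizes $f\sim f'$. The quasiconformal map $h'\circ k\circ h^{-1}$ equals $\psi_{g'}\circ\psi_g^{-1}$ on the basin of $\infty$, and it conjugates $g$ to $g'$ near $K(g)$. Hence $g\sim g'$. The converse holds by symmetry.

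The two projections of $\Gamma_0$ are continuous surjections between compact Hausdorff spaces, so they are quotient maps. Thus both reduced boundaries are the quotient of $\Gamma_0$ by one and the same equivalence relation. ∎

## 6. Primitive components

It remains to prove part 2 of Theorem C. The Key Lemma provides a local conformal conjugacy, and we must turn it into an affine one.

### 6.1. Semiconjugacies

We use two known results.

* **Inou** [I2, Theorem 1]. Suppose that two polynomials $F$ and $G$ have conformally conjugate polynomial-like restrictions of degree at least two. Then there are nonconstant polynomials $R,\varphi,\varphi'$ with $F\circ\varphi=\varphi\circ R$ and $G\circ\varphi'=\varphi'\circ R$.
* **Engstrom** [En]. Suppose that $a\circ b=a'\circ b'$ for nonconstant polynomials. Then $a$ and $a'$ have a common left compositional factor of degree $\gcd(\deg a,\deg a')$. If $\deg a=\deg a'$, then $a=a'\circ\ell$ and $b=\ell^{-1}\circ b'$ for an affine map $\ell$.

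The next lemma is a special case of Ritt's theory, and we include a proof.

**Lemma 6.1.** *Let $f$ be a polynomial of degree $d\ge3$ whose critical points are simple and have infinite, pairwise disjoint orbits. If $f^m\circ\varphi=\varphi\circ R$ for nonconstant polynomials $\varphi$ and $R$, then $R$ is affinely conjugate to $f^m$.*

*Proof.* The $d-1$ critical values of $f$ are distinct. Hence $f$ is not a composition of two nonlinear polynomials. Also, an affine map $\ell$ with $f\circ\ell=f$ fixes every critical point, so it is the identity.

Suppose that $\gcd(d,\deg\varphi)>1$. By Engstrom's theorem, $\varphi=f\circ\varphi_1$. Then $f\circ(f^m\circ\varphi_1)=f\circ(\varphi_1\circ R)$, and the same theorem gives $f^m\circ\varphi_1=\varphi_1\circ R$. By induction we may assume that $\deg\varphi$ is coprime to $d$. We claim that $\varphi$ is then affine.

The degree of $z\mapsto(\varphi(z),R(z))$ onto its image divides both $\deg\varphi$ and $d^m$, so it is one. Thus, for generic $x$, the map $R$ sends $\varphi^{-1}(x)$ bijectively onto $\varphi^{-1}(f^m(x))$. By continuity it is onto for every $x$.

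Suppose that $f^m(x)$ is a critical value of $\varphi$ and that $x$ is not critical for $f^m$. Choose $z\in\varphi^{-1}(x)$ such that $R(z)$ is critical for $\varphi$. Comparing local degrees at $z$ shows that $z$ is critical for $\varphi$. So the finite set of critical values of $\varphi$ contains all the noncritical $f^m$-preimages of its points.

Every point has at least $d-2\ge1$ noncritical $f$-preimages. A periodic point is not a critical value, so it has a noncritical preimage that is not periodic. Hence every point has a backward orbit of noncritical points that is eventually injective. It follows that $\varphi$ has no critical value, and so it is affine. ∎

### 6.2. Proof of Theorem C

Assume that $\mathcal H$ is not of disjoint type and that $\chi$ extends continuously. Some base vertex $v_0$ satisfies the hypothesis of Lemma 3.1. By (R1), there is a cusp $f\in\mathcal R(\mathcal H)$ whose renormalization is hybrid conjugate to the map given by that lemma. By Proposition 3.2, $f\in\overline{\mathcal H}$.

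Let $g\in\mathcal R(\mathcal H')$ be the limit of $\chi$ at $f$. For each $s$, take $f_n$ from Proposition 3.2 and put $g_n=\chi(f_n)$.

We check hypothesis 2 of the Key Lemma as in [DH, Chapter II]. By (R2), the fundamental annuli move continuously near $f$ and near $g$. The straightening construction [IK, Section 2] therefore gives conjugacies of locally bounded dilatation, onto regions bounded by fixed equipotentials. Compose the conjugacy for $f_n$ with the inverse of the one for $g_n$. These compositions are uniformly quasiconformal homeomorphisms between the domains, and they send critical points to critical points. So they lie in a compact family that depends only on $f$ and $g$.

The return maps at $v_0$ are restrictions of iterates $f^m$ and $g^{m'}$. By the Key Lemma, they are conformally conjugate. The renormalizations of $f$ and $g$ are quasiconformally conjugate, so both polynomials satisfy the hypothesis of Lemma 6.1.

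Inou's theorem and Lemma 6.1 show that $f^m$ and $g^{m'}$ are affinely conjugate. In particular $m=m'$, and there is an affine map $\ell$ such that $\tilde f=\ell\circ f\circ\ell^{-1}$ satisfies
$$\tilde f^{\,m}=g^m=:Q .$$

**Claim.** $\tilde f=g$.

By Engstrom's theorem, $g=\ell_1\circ\tilde f=\tilde f\circ\ell_2$ for affine maps $\ell_1$ and $\ell_2$. So $g$ and $\tilde f$ have the same critical points and the same critical values.

The polynomial $Q$ has exactly $m$ parabolic fixed points. Let $B_1,\dots,B_m$ be their full basins. Extend the height to an $\tilde f$-invariant function on $\bigcup B_i$, and likewise to a $g$-invariant function. On each $B_i$, both functions are imaginary parts of attracting Fatou coordinates of $Q$. Their difference is therefore constant on each $B_i$.

Every critical point of $\tilde f$ in $\bigcup B_i$ has a preimage of order less than $m$ in each $B_i$. Hence the largest $\tilde f$-height of a critical point of $Q$ in $B_i$ does not depend on $i$. The same holds for the $g$-height. So the two height functions differ by a single constant, and the $\tilde f$-height is also $g$-invariant.

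Let $c$ be a critical point in $\bigcup B_i$. Then $g(c)=\tilde f(c')$ for a critical point $c'$ of the same height as $c$. By Lemma 3.1, $c'=c$, so $\ell_1$ fixes $\tilde f(c)$. There are at least two such critical values. Hence $\ell_1$ is the identity, which proves the claim.

Both $f$ and $g$ are monic and centered, so $\ell(z)=\zeta z$ with $\zeta^{d-1}=1$. The polynomials $\ell\circ f_n\circ\ell^{-1}$ lie in $\ell\,\mathcal H\,\ell^{-1}$ and converge to $g$, and their return maps have phase $s$. If $\operatorname{Im}s$ is large, Proposition 3.2 shows that they eventually lie in $\mathcal H'$. Therefore $\mathcal H'=\ell\,\mathcal H\,\ell^{-1}$. ∎
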